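# First-passage limit shapes: no flat edges in the plane, no vertices in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider first-passage percolation on $\mathbb Z^d$ with i.i.d. weights of finite mean. For $d=2$ we prove that the only line segments in the boundary of the limit shape are the Durrett–Liggett edges. In particular, the shape is strictly convex for every continuous weight law. For continuous laws we also prove that the shape has no vertex in any dimension. Hence it is never a polytope, and in the plane its boundary is $C^1$.

## 1. Introduction

Give the edges of $\mathbb Z^d$, $d\ge2$, i.i.d. weights $t_e\ge0$. We assume throughout that
$$\mathbb E t_e<\infty,\qquad \mathbb P(t_e=0)<p_c(d).$$
Let $T(\gamma)$ be the total weight of a path $\gamma$, and let $T(x,y)$ be the infimum over paths from $x$ to $y$. The time constant $\mu(z)=\lim T(0,nz)/n$ is a norm. Its unit ball $\mathcal B$ is the limit shape [5, 12].

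Let $a$ be the minimum of the support of $t_e$, so that $\mu\ge a\|\cdot\|_1$. Call $z\in\partial\mathcal B$ *saturated* if $\mu(z)=a\|z\|_1$. It is a classical conjecture that $\mathcal B$ is strictly convex and differentiable away from saturated points; see [2, 3].

### Previous results

* Let $d=2$ and let $t_e$ be nonconstant. Saturated points exist exactly when $a>0$ and $\mathbb P(t_e=a)\ge\vec p_c$, the oriented percolation threshold. They form four segments, which shrink to points at the threshold (Durrett–Liggett [8], Marchand [13]). Auffinger and Damron [2] proved that $\partial\mathcal B$ is differentiable at their endpoints.
* For stationary ergodic weights, every symmetric convex body is a limit shape [10]. So independence is essential.
* A 2026 preprint of OpenAI [15] proves strict convexity in $d=2$ for exponential weights, and differentiability for Gamma weights.
* Janjigian, Rassoul-Agha and Seppäläinen [11] adapted that differentiability proof to the directed corner growth model with general weights. They expect the same extension for first-passage percolation, and they announce work on strict concavity in the directed model.

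The preprint [16] mentions a later improvement of [15]. Its text was not available to me, so I cannot compare hypotheses with it. For $d\ge3$, I know of no result that excludes a polytope for any continuous law.

### Results

A *vertex* of $\mathcal B$ is a boundary point whose supporting functionals span the dual of $\mathbb R^d$. For $d=2$ this is a corner.

**Theorem 1.** *If $d=2$, every maximal nondegenerate segment of $\partial\mathcal B$ contains a saturated point.*

**Theorem 2.** *For every $d\ge2$, every vertex of $\mathcal B$ is saturated.*

**Corollary 3.** *Let $d=2$ and let $t_e$ be nonconstant. Then $\partial\mathcal B$ is $C^1$. It contains a segment if and only if $a>0$ and $\mathbb P(t_e=a)>\vec p_c$. In that case its only maximal segments are the four Durrett–Liggett edges.*

*Proof.* By [2, 13], the supporting line at a saturated point is unique and contains a side of $\{a\|z\|_1=1\}$. So a segment through a saturated point consists of saturated points. Now apply Theorems 1 and 2. ∎

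**Corollary 4.** *If $\mathbb P(t_e=a)<p_c(d)$, for instance if $t_e$ is continuous, then $\mathcal B$ has no vertex and is not a polytope.*

*Proof.* The time constant $\mu'$ of the weights $t_e-a$ is a norm, and $\mu\ge a\|\cdot\|_1+\mu'$. So no point is saturated. ∎

Theorem 1 is the main result. It determines all flat edges for every finite-mean law, with arbitrary atoms and no density assumption.

### Method

Georgiou, Kumar and Seppäläinen [9] analyse TASEP with discontinuous rates without knowing its invariant measures. They use an envelope formula, cut an optimal path at successive columns, compare each piece with the homogeneous shape function, and build competing paths from crossings of thin parallelograms.

Our analysis of a hypothetical flat edge has some similar steps. An envelope formula gives a maximum principle (Section 4). Cutting a geodesic at columns produces cheap crossings of very thin tubes (Section 5). Reassembling them shows that the cost of confining a path to a strip decays faster than any power of the width (Section 6). A local modification shows that this is impossible (Section 7).

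The proof of Theorem 2, in Section 8, has the same outline as the planar differentiability arguments of [15, 11]: thin tubes, a change of measure, and path counting. We carry it out in every dimension with only a first moment.

## 2. Tools

Constants $c,C$ depend only on the weight law and on the face or vertex under study, unless stated otherwise. We write $B(x,r)$ for a Euclidean ball and $\operatorname{osc}$ for maximum minus minimum. "With high probability" means with probability tending to one.

**Concentration.** Geodesics exist almost surely. Damron and Kubota [7, Proposition 1.1 and Theorem 2.1] give
$$\mu(z)\le \mathbb ET(0,z)\le\mu(z)+C|z|^{3/5},\qquad \mathbb P\big(T(0,z)\le\mu(z)-s\big)\le e^{-cs^2/|z|}\quad(s\ge0).\tag{2.1}$$
In particular $\mathbb E|T(0,z)-\mu(z)|\le C|z|^{3/5}$. Their moment hypothesis is that the minimum of $d$ weights is square integrable. It holds because
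$$\mathbb E\min(X_1,\dots,X_k)^k\le\prod_i\mathbb EX_i\quad\text{for independent }X_i\ge0.\tag{2.2}$$

**Lattice animals.** Mark sites of $\mathbb Z^2$, each with probability at most $p$, with bounded range of dependence. Let $\mathcal N_k$ be the largest number of marked sites in a connected set of at most $k$ sites containing $0$. Then
$$\mathbb E\mathcal N_k\le Ck\sqrt p,\tag{2.3}$$
where $C$ depends only on the range. The independent case is [14, Proposition 2.2]. The general case follows by splitting $\mathbb Z^2$ into residue classes.

**Potentials.** For a linear functional $\ell\le\mu$, put $\psi=\mu-\ell$. For a path $\gamma$ from $x$ to $y$, put
$$A(\gamma)=T(\gamma)-\ell(y-x).$$
The next lemma is a version of the averaged Busemann function of Damron and Hanson [6].

**Lemma 5.** *Let $\ell$ be a limit of gradients of $\mu$. On an extension of the probability space there is $U:\mathbb Z^d\to\mathbb R$, with $U(0)=0$, such that:*

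1. *The weights and the increments of $U$ are jointly stationary, and $\mathbb EU(y)=0$.*
2. *The reduced cost $r(\gamma)=A(\gamma)-U(y)+U(x)$ of any path from $x$ to $y$ satisfies $0\le r(\gamma)\le2T(\gamma)$.*
3. *Each vertex of any finite set is the endpoint of a path that starts outside the set and has $r=0$.*

*Proof.* Let $\mu$ be differentiable at $z$, and let $\delta>0$ be small. Choose $X$ uniformly among the lattice points of $-m(z+[0,\delta]^d)$, independently of the weights. Put $H(y)=T(X,y)-T(X,0)$. Then $|H(y)-H(x)|\le T(x,y)$, which gives tightness and uniform integrability.

On a finite set not containing $X$, $H$ satisfies an envelope formula: $H(y)$ is the minimum of $H(x)+T(\gamma)$ over the finitely many self-avoiding paths $\gamma$ that run inside the set to $y$ from an outer boundary vertex $x$. This formula and the preceding inequality are closed conditions.

Telescoping along coordinate lines and using (2.1) shows that, as $m\to\infty$, $\mathbb EH(e_j)$ tends to the average of $\partial_j\mu$ over $z+[0,\delta]^d$. Every weak limit is stationary. Take subsequential weak limits of the pair (weights, $H$) as $m\to\infty$, then $\delta\to0$, then $\nabla\mu(z)\to\ell$. Set $U=H-\ell$. ∎

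**Slow pieces.** Suppose $\{\mu=\ell=1\}$ contains no saturated point. By compactness there is $\varepsilon>0$ with
$$\max\{\psi(z),\ \mu(z)-a\|z\|_1\}\ge4\varepsilon\|z\|_1\quad\text{for all }z.$$
An *$R$-piece* is a path whose displacement $\Delta$ has $\|\Delta\|_1=R$. It is *fast* if $T\le\mu(\Delta)-\varepsilon R$, and *slow* if $T\ge(a+3\varepsilon)R$. For an $R$-piece,
$$\text{not fast}\Rightarrow A\ge-\varepsilon R,\qquad \text{neither fast nor slow}\Rightarrow A\ge3\varepsilon R.\tag{2.4}$$

To *lower* a set of $R$ edges is to replace their weights by weights conditioned to be at most $a+\varepsilon$, coupled so that no weight increases. The new law has density at most $q^{-R}$, where $q=\mathbb P(t_e\le a+\varepsilon)>0$. If we lower a shortest lattice path between the ends of a slow piece and reroute through it, we save at least $2\varepsilon R$.

## 3. The cost of confinement

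In Sections 3–7, $d=2$ and $[u_1,u_2]$ is a maximal nondegenerate segment of $\partial\mathcal B$. Define $\ell$ by $\ell(u_1)=\ell(u_2)=1$. Then $\ell$ is a gradient of $\mu$, and $\psi$ vanishes exactly on the cone spanned by $u_1,u_2$. Take $U$ and $r$ from Lemma 5, and put
$$v_1=2u_1+u_2,\qquad v_2=u_1+2u_2.$$

Paths may now start or end inside an edge, paying a proportional weight. Functions on vertices are extended linearly along edges. Thus $r$ remains nonnegative and additive. All widths and lengths below exceed a large constant.

For a directed segment $\sigma$, its *$w$-tube* is the rectangle with axis $\sigma$ and half-width $w$. A *crossing* is a path in the tube from its initial side to its terminal side. Let $\rho_w(\sigma)$ be the minimum of $r$ over crossings. Our main quantity is
$$\lambda(n)=\sup\Big\{\frac n{|\sigma|}\,\mathbb E\rho_n(\sigma):\ \sigma\text{ has direction }v_1\text{ or }v_2,\ |\sigma|\ge n\Big\}.$$
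We use two deterministic facts.

**Gluing.** There is a constant $b$ with the following property. Take a polygonal line, possibly closed, whose sides have length at least $3bw$ and are parallel to $u_1,u_2,v_1$ or $v_2$, with consecutive sides nonparallel. Extend each side by $bw$ at both ends, and choose a crossing of each resulting $w$-tube. Then subpaths of these crossings concatenate in order, with junctions within $Cw$ of the corners.

To see this, consider the part of a tube within longitudinal distance $bw$ of a corner. Take the subcrossing that ends at the first visit to its far side and starts at the preceding visit to its near side. For large $b$, the two subcrossings at a corner traverse a common parallelogram in different directions, so they meet. The subcrossings at the two ends of a side occur in the correct order.

**Splitting.** If $\tau$ and $\sigma$ have the same direction and $|\tau|\ge2k|\sigma|$, there are deterministic lattice translates $\sigma_1,\dots,\sigma_k$ of $\sigma$ with
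$$\sum_i\rho_{2w}(\sigma_i)\le\rho_w(\tau).\tag{3.1}$$
Indeed, place the $\sigma_i$ within $O(1)$ of separated subsegments of $\tau$, and use $r\ge0$.

Finally, consider a line with direction $v_j=c_1u_1+c_2u_2$. A *zigzag of mesh $L$* along it is a polygonal line with sides alternately $Lc_1u_1$ and $Lc_2u_2$, whose midpoints all lie on the line.

**Lemma 6.** $\lambda(n)\le Cn^{4/5}$.

*Proof.* Glue along a zigzag of mesh $Cw$, with $w=cn$. It then suffices to show $\mathbb E\rho_w(\sigma)\le Cw^{4/5}$ when $\sigma$ has direction $u_i$ and $w\le|\sigma|\le Cw$.

Extend $\sigma$ by $w$ at both ends, and let $x,y$ be vertices nearest the new ends. A geodesic from $x$ to $y$ has expected reduced cost $\mathbb ET(x,y)-\ell(y-x)\le Cw^{3/5}$. It contains a crossing unless it visits a vertex $z$ at distance $w/2+O(1)$ from $[x,y]$.

Since $u_i$ spans an extreme ray of $\{\psi=0\}$, compactness gives $\psi(z-x)+\psi(y-z)\ge cw$ for all such $z$. By (2.1) and a union bound, such a visit has probability at most $Cw^{-2/5}$.

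Applying (2.2) to two disjoint deterministic crossings gives $\mathbb E\rho_w(\sigma)^2\le Cw^2$. By Cauchy–Schwarz, the exceptional event contributes at most $Cw^{4/5}$. ∎

## 4. Local approximation of the potential

From now on $n$ is a large power of $2$. For a bounded region $D$, let $\mathbb E_D$ denote conditional expectation given the weights of the edges meeting $D$. By independence, $\mathbb E_D\mathbb E_{D'}$ is conditional expectation given the edges that meet both regions.

**Lemma 7.** *There is an integer $b_1\ge10$ such that, whenever $D\supset B(x,b_1n)$,*
$$\mathbb E\operatorname{osc}_{B(x,4n)}(U-\mathbb E_DU)\le C\lambda(n).$$

*Proof.* Take a second copy of (weights, $U$), conditionally independent of the first given the edges meeting $D$. Denote its potential and reduced cost by $U'$ and $r'$. Put $G=U'-U$. Along a path in $D$, the increment of $G$ equals $r-r'$.

Take a parallelogram centred at $x$ with sides $Cnv_1$ and $Cnv_2$. Its boundary consists of two directed routes between opposite corners. For the extended sides of one route choose $r$-minimizing crossings of the $n$-tubes. For the other route choose $r'$-minimizing crossings. Let $S$ be the sum of these four minimal costs, so that $\mathbb ES\le C\lambda(n)$.

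Glue the first route to the reverse of the second. With suitable constants this gives a loop in $B(x,b_1n)$ that winds around $B(x,5n)$. On the first route $G$ increases by at most $r$. On the reversed second route it increases by at most $r'$. So the oscillation of $G$ on the loop is at most $S$.

Let $y$ be a vertex of $B(x,5n)$. By Lemma 5(3), there is a path with $r=0$ from far away to $y$. After its last visit to the loop it stays in $D$, and $G$ does not increase along that part. Hence $G(y)$ is at most the maximum of $G$ on the loop. Using $r'$ instead, $G(y)$ is at least the minimum.

Thus $\operatorname{osc}_{B(x,4n)}G\le S$. Average over the second copy and apply Jensen's inequality. ∎

**Lemma 8.** *There is a random function $f_n$ such that $f_n(y)$ depends only on the weights within $Cn$ of $y$, $\mathbb Ef_n(y)=0$, $\mathbb E|f_n(y)|\le Cn$, and for each fixed $k$,*
$$\sup_x\mathbb E\operatorname{osc}_{B(x,kn)}(U-f_n)\le C_k\lambda(n).\tag{4.1}$$

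*Proof.* For finite families of random variables, write $Z\approx Z'$ if $\mathbb E\max|Z-Z'|\le C\lambda(n)$. Conditional expectations preserve this relation.

Let $P$ be a curve of length at most $Cn$, and let $Z$ be a family of differences $U(y)-U(y')$ with $y,y'$ within $2n$ of $P$. Applying Lemma 7 to overlapping balls gives
$$Z\approx\mathbb E_DZ\quad\text{whenever $D$ contains the $b_1n$-neighbourhood of $P$.}\tag{4.2}$$

For $x\in n\mathbb Z^2$ put
$$Q_x=x+[0,n)^2,\qquad D_x=B(x,10b_1n),\qquad x^*=x+(100b_1n,0).$$
For vertices $y\in Q_x$ define
$$f_n(y)=\mathbb E_{D_x}[U(y)-U(x^*)].$$
Only (4.1) needs proof.

Let $Z=(U(y)-U(x^*))_{y\in Q_x}$. Let $D^+$ and $D^-$ be the unions of $D_x\cup D_{x^*}$ with the $b_1n$-neighbourhoods of the upper and lower semicircles from $x$ to $x^*$. An edge that meets both $D^+$ and $D^-$ meets $D_x\cup D_{x^*}$. Using (4.2) twice,
$$Z\approx\mathbb E_{D^+}\mathbb E_{D^-}Z=\mathbb E_{D_x\cup D_{x^*}}Z.$$

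Let $Q_{x'}$ equal or touch $Q_x$, and put $D=D_x\cup D_{x'}$. Applying $\mathbb E_D$ gives
$$\mathbb E_D[U(y)-U(x^*)]\approx f_n(y)\qquad(y\in Q_x),$$
and likewise for $x'$. By (4.2), $U(x'^*)-U(x^*)$ is approximated by its conditional expectation given $D_{x^*}$. That variable has mean zero and is independent of the edges meeting $D$. So $\mathbb E_D[U(x'^*)-U(x^*)]\approx0$.

Therefore, for $y\in Q_x$ and $y'\in Q_{x'}$,
$$U(y')-U(y)\approx\mathbb E_D[U(y')-U(y)]\approx f_n(y')-f_n(y).$$
Summing over neighbouring squares gives (4.1). ∎

Now let $g=f_{2n}-f_n$, and choose a vertex $z$ at distance $Cn$ from $B(x,kn)$. Then $g(z)$ has mean zero and is independent of the values of $g$ on that ball. Jensen's inequality and (4.1) give
$$\mathbb E\max_{B(x,kn)}|f_{2n}-f_n|\le\mathbb E\max_{B(x,kn)}|g-g(z)|\le C_k\big(\lambda(n)+\lambda(2n)\big).\tag{4.3}$$

Fix an integer $\beta\ge1$. The constants $c,C$ will not depend on it. Define
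$$\Lambda=\Lambda(n)=\max\Big\{n^{-\beta},\ \sup_{j\ge0}2^{-4j/5}\lambda(2^jn)\Big\}.$$
This is finite by Lemma 6. Write $f=f_n$ and $V=U-f$. For $K\ge1$ and $|x-y|\le Kn$,
$$\mathbb E\max\big\{|V(y')-V(x')|:\ x'\in B(x,kn),\ y'\in B(y,kn)\big\}\le C_kK^{4/5}\Lambda.\tag{4.4}$$
To prove this, choose $i$ with $K\le2^i<2K$, write
$$V=(U-f_{2^in})+\sum_{j<i}(f_{2^{j+1}n}-f_{2^jn}),$$
and apply (4.1) and (4.3).

For a path from $x$ to $y$, define the *corrected cost*
$$A^f(\gamma)=A(\gamma)-f(y)+f(x)=r(\gamma)+V(y)-V(x).\tag{4.5}$$
Unlike $r(\gamma)$, it depends only on the weights within $Cn$ of $\gamma$.

## 5. Cheap crossings of thin tubes

**Lemma 9.** *Fix an integer $K\ge C$ and $u\in\{u_1,u_2\}$. For $n\ge n_0(K,\beta)$ there are a segment $\tau$ of direction $u$ and length at least $cKn$, and an event $E$, such that*
$$\mathbb P(E)\ge c,\qquad \mathbb E[\rho_{Cn}(\tau);E]\le CK^{9/10}\Lambda.$$
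*The event $E$ depends only on edges that lie within $CKn$ of $\tau$ and within $Cn$ of the line through $\tau$. The constants do not depend on $K$.*

*Proof.* Take $u=u_1$, and write $z=s(z)u_1+h(z)u_2$. Put $N=n^{5\beta+10}$ and $m=N/(Kn)$. Let $\gamma$ be a self-avoiding geodesic from $0$ to a vertex $y$ nearest $Nu_1$.

By (2.1), the following event $\mathcal G$ has high probability as $n\to\infty$:

* $T(x,x')\ge\mu(x'-x)-\max(n,|x'-x|)^{3/5}$ for all vertices $x,x'\in B(0,N^2)$;
* $A(\gamma)\le N^{4/5}$ and $|f(0)|+|f(y)|\le N^{4/5}$.

On $\mathcal G$ we have $\gamma\subset B(0,CN)$ and
$$A^f(\gamma)\le2N^{4/5}\le2m\Lambda.\tag{5.1}$$

*Step 1: the geodesic is mostly straight.* Work on $\mathcal G$. For $L\ge n$, cut $\gamma$ at each first vertex at distance at least $L$ from the previous cut. Each complete part takes time at least $cL$. So there are at most $1+CN/L$ parts, and $\gamma$ meets at most $C(1+N/L)$ squares of the $L$-grid.

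Let $\Delta_i$ be the displacements of the parts for $L=n$. Then
$$\sum_i\psi(\Delta_i)\le A(\gamma)+C(N/n)n^{3/5}=o(N).$$
For every $\theta>0$, compactness gives $s(z)^-+h(z)^-\le\theta|z|+C_\theta\psi(z)$. Also $\sum_ih(\Delta_i)=O(1)$ and $\sum_i|\Delta_i|\le CN$. Hence
$$\sum_i\big(|h(\Delta_i)|+s(\Delta_i)^-\big)=o(N).\tag{5.2}$$

For $0\le k<N/n$, let $y_k$ be the first vertex of $\gamma$ with $s\ge kn$. Given a residue $k_0\in\{0,\dots,K-1\}$, call the subpaths from $y_k$ to $y_{k+K}$ with $k\equiv k_0\pmod K$ *links*. There are $m+O(1)$ links.

Suppose the parts contained in a link contribute at most $n$ to (5.2). Then the link stays within $Cn$ of $[y_k,y_k+Knu_1]$ and ends within $Cn$ of the terminal point of this segment. Call such a link *straight*. Since $K$ is fixed, all but $o(m)$ links are straight. Moreover,
$$|h(y_{k_0})|+\sum_{k\equiv k_0}|h(y_{k+K})-h(y_k)|\le Cmn.\tag{5.3}$$

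*Step 2: good vertices.* Put $n_j=2^jn$. For a square $Q$ of the $n_j$-grid, let
$$Y(Q)=\max_Q|f_{n_{j+1}}-f_{n_j}|+\sup_\pi\big(-A^{f_{n_j}}(\pi)\big),$$
where $\pi$ ranges over paths within distance $2n_j$ of $Q$. Both terms are nonnegative and depend only on weights within $Cn_j$ of $Q$. By (4.1), (4.3), (4.5) and $r\ge0$, we have $\mathbb EY(Q)\le C2^{4j/5}\Lambda$.

Mark $Q$ if $Y(Q)>S2^{9j/10}\Lambda$, where $S$ is a constant chosen below. This has probability at most $C2^{-j/10}/S$. We use the levels with $n_j\le C'N$, where $C'N$ exceeds twice the diameter of $\gamma$ on $\mathcal G$. Call a vertex *good* if it lies in no marked square of these levels.

A square of level $j$ contains at most $C2^j$ of the $y_k$. By (2.3) and Step 1, the expected number of $y_k$ that are not good, on $\mathcal G$, is at most
$$\sum_jC2^j\,\frac N{n_j}\Big(\frac{2^{-j/10}}S\Big)^{1/2}\le CS^{-1/2}\frac Nn.$$
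Choose a deterministic residue $k_0$ that contributes at most $CS^{-1/2}m$ to this expectation. Fix $S$ large, independently of $K$. Then with probability at least $1/2$:

* $\mathcal G$ holds;
* $0$ and $y$ are good;
* at most $m/10$ of the $y_k$ with $k\equiv k_0$ are not good.

*Step 3: most links are cheap.* Work on this last event. Let $\pi$ be a subpath of $\gamma$ with good endpoints, and let $j$ be least with $n_j\ge\operatorname{diam}\pi$. Use goodness at level $j$ to bound $A^{f_{n_j}}(\pi)$ from below. Use it at lower levels to bound $|f_{n_j}-f|$ at the two endpoints. This gives
$$A^f(\pi)\ge-C\big(1+\operatorname{diam}(\pi)/n\big)^{9/10}\Lambda.$$

Cut $\gamma$ at the good $y_k$ with $k\equiv k_0$. There are at most $m+3$ portions. By Step 1, the sum of $1+\operatorname{diam}(\pi)/n$ over them is at most $CKm$. By concavity, the negative parts of their corrected costs sum to at most $CmK^{9/10}\Lambda$. By (5.1), so do the positive parts.

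Thus, for a constant $C_1$, all but $m/10$ portions have $A^f\le C_1K^{9/10}\Lambda$. Every link with good endpoints is a portion. So at least $m/2$ links are straight and satisfy this bound.

*Step 4: passing to a fixed tube.* For $(i,i')\in\mathbb Z^2$, let $\sigma_{i,i'}$ be the segment that starts at $(k_0+iK)nu_1+i'nu_2$ and has displacement $Knu_1$. Let $E_{i,i'}$ be the event that some path

* stays within $C_2n$ of $\sigma_{i,i'}$,
* starts and ends within $C_2n$ of its respective endpoints, and
* has $A^f\le C_1K^{9/10}\Lambda$.

This event depends only on edges within $Cn$ of $\sigma_{i,i'}$. So the range of dependence in $(i,i')$ is bounded independently of $K$.

For a suitable $C_2$, the links from Step 3 witness these events at $m/2$ or more distinct sites. By (5.3), those sites lie in a connected set of at most $Cm$ sites containing $0$. Thus (2.3) gives
$$m/4\le Cm\,\sup_{i,i'}\mathbb P(E_{i,i'})^{1/2}.$$
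Choose $E=E_{i,i'}$ with $\mathbb P(E)\ge c$, and let $\tau$ be the middle half of $\sigma_{i,i'}$. A witnessing path contains a crossing of the $C_2n$-tube of $\tau$. The bound on its reduced cost follows from (4.5) and (4.4). ∎

## 6. Self-improvement

**Proposition 10.** *For every $\beta$, we have $\lambda(n)\le C_\beta n^{-\beta}$ for all large powers of two $n$.*

*Proof.* Let $M$ be a large integer, and put
$$K=M^{20\beta+40},\qquad w=Mn,\qquad L=M^2n.$$
Take $n\ge n_0(K,\beta)$. Constants below do not depend on $M$.

*Step 1: short cheap crossings.* We claim that each segment $\sigma$ of direction $u_i$, with $w\le|\sigma|\le CL$, has an event $E_\sigma$ depending only on edges within $CKn$ of $\sigma$, such that
$$\mathbb P(E_\sigma^c)\le e^{-cM},\qquad\mathbb E[\rho_w(\sigma);E_\sigma]\le CM^3K^{-1/10}\Lambda.\tag{6.1}$$

Take $\lfloor cM\rfloor$ lattice translates of the pair $(\tau,E)$ from Lemma 9. Displace them perpendicularly to $\tau$, up to $O(1)$ errors, by at most $w/4$, so that they use disjoint sets of edges. Let $E'$ be the union of the translated events, and let $\tau'$ be the middle half of $\tau$. Then
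$$\mathbb P(E')\ge1-e^{-cM},\qquad \mathbb E[\rho_{w/2}(\tau');E']\le CMK^{9/10}\Lambda.$$
Apply (3.1) with $k=\lfloor cK/M^2\rfloor$. One of the $k$ translates of $\sigma$ satisfies (6.1) with the event $E'$. Translating back proves the claim.

*Step 2: a long crossing.* Take a line of direction $v_j$ and a zigzag of mesh $L$ along it. Extend the sides by $bw$, and group them into *blocks* of $K$ consecutive sides. Let $I_i$ be the segment of the line from the midpoint of the first side of block $i$ to that of block $i+1$. Its length $W$ is comparable to $KL$.

Call a block *bad* if $E_\sigma$ fails for one of its sides. This has probability at most $\delta=Ke^{-cM}$. For large $M$, nonadjacent blocks depend on disjoint sets of edges. So $k$ given consecutive blocks are all bad with probability at most $\delta^{k/2}$.

Consider blocks $1,\dots,m$. A *run* is a maximal interval of bad blocks among them. For an interval $J$ of blocks, let $J^+$ be the union of the $I_i$ over $J$ and its two neighbouring blocks.

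Follow the zigzag through the blocks that are not bad, and follow the line across each run. Switch at the midpoints of the sides adjacent to the run. Gluing gives
$$\rho_{CL}(I_2\cup\dots\cup I_{m-1})\le\sum_\sigma\rho_w(\sigma)\mathbf 1_{E_\sigma}+\sum_{\text{runs }J}\rho_w(J^+).\tag{6.2}$$
By (6.1), the first sum has expectation at most $CmM^3K^{9/10}\Lambda$.

*Step 3: the cost of the runs.* Let $J$ be a fixed interval of $k$ blocks. Translate $J^+$ perpendicularly by $\pm Cn$. Let $X_1,X_2$ be the minima of $(A^f)^+$ over crossings of the $n$-tubes of the two translates. Choose the constant so that $X_1$ and $X_2$ are independent. For large $M$, both tubes lie in the $w$-tube of $J^+$.

Let $Z_i$ be the maximum of $|V(y')-V(x')|$ over $x',y'$ within $C'n$ of the respective ends of $I_i$, with $C'$ large. By (4.4), $\mathbb EZ_i\le C(W/n)^{4/5}\Lambda$. Let $Z_J$ be the sum of the $Z_i$ with $I_i\subset J^+$.

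Every crossing of either narrow tube satisfies $|r-A^f|\le Z_J$. Together with the definition of $\lambda(n)$, this gives
$$\rho_w(J^+)\le\min(X_1,X_2)+Z_J,\qquad \mathbb EX_1,\ \mathbb EX_2\le Ck(W/n)\Lambda.$$
By (2.2) and Cauchy–Schwarz,
$$\mathbb E[\min(X_1,X_2);\ J\text{ is a run}]\le Ck(W/n)\Lambda\,\delta^{k/4}.$$
Each $Z_i$ occurs in $Z_J$ for at most two runs. Summing over intervals, the second sum in (6.2) has expectation at most
$$Cm\big[(W/n)\delta^{1/4}+(W/n)^{4/5}\big]\Lambda\le CmM^3K^{9/10}\Lambda$$
for large $M$.

*Step 4: iteration.* Choose a power of two $\Theta$, comparable to $M^2$, such that $\Theta n$ is at least twice the half-width $CL$ in (6.2). Apply (3.1) and let $m\to\infty$. Since $W$ is comparable to $KL$, we obtain
$$\lambda(\Theta n)\le CM^3K^{-1/10}\Lambda(n)=CM^{-2\beta-1}\Lambda(n).$$
Fix $M$, depending on $\beta$, so that the right side is at most $\Theta^{-\beta}\Lambda(n)$. This holds for all large $n$.

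Apply it at every scale $2^jn$, and use $\Lambda(2^jn)\le2^{4j/5}\Lambda(n)$. Since also $(\Theta n)^{-\beta}\le\Theta^{-\beta}\Lambda(n)$, we get
$$\Lambda(\Theta n)\le\Theta^{-\beta}\Lambda(n).$$
Iterating proves the proposition. ∎

## 7. Proof of Theorem 1

Suppose $[u_1,u_2]$ contains no saturated point, so that (2.4) applies.

Let $\sigma$ have direction $v_1$ and length $n^3$, and let $\Omega$ be its $2n$-neighbourhood. Let $\gamma$ be a self-avoiding crossing of its $n$-tube that minimizes $r$. Then
$$\mathbb Er(\gamma)+\mathbb E\operatorname{osc}_\Omega V\le Cn^2\lambda(n).$$
By Proposition 10, with high probability $r(\gamma)\le1$ and $A^f(\gamma)\le1$.

Let $\mathcal A$ be the event that some path in $\Omega$ has $A^f\le-1$. It depends only on the weights. By (4.5),
$$\mathbb P(\mathcal A)\le Cn^2\lambda(n).\tag{7.1}$$
We show that $\mathbb P(\mathcal A)$ is at least a fixed power of $1/n$.

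Let $x_0,y_0$ be vertices nearest the ends of the middle third of $\sigma$. The path $\gamma$ contains a subpath $\gamma'$ that stays within $2n$ of the middle third and runs from a vertex of $B(x_0,2n)$ to a vertex of $B(y_0,2n)$. By (2.1),
$$\mathbb E(U(y_0)-U(x_0))^+\le\mathbb E\big(T(x_0,y_0)-\ell(y_0-x_0)\big)^+\le Cn^{9/5}.$$
Summing increments over edges shows that the oscillation of $U$ on each of the two balls has mean at most $Cn^2$. So with high probability $A(\gamma')\le n^{5/2}$.

Let $R=\lceil C\log n\rceil$ with $C$ large. By (2.1), with high probability $\Omega$ contains no fast $R$-piece. Cut $\gamma'$ into consecutive $R$-pieces and a remainder with $A\ge-CR$. There are at least $cn^3/R$ pieces. If none were slow, (2.4) would give $A(\gamma')\ge cn^3$. So with high probability one of them is slow.

There are at most $Cn^4R$ choices for its endpoints. Hence there are deterministic $x,y$ near the middle third such that, with probability at least $n^{-5}$, $A^f(\gamma)\le1$ and $\gamma$ contains a slow $R$-piece from $x$ to $y$.

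Lower a fixed shortest lattice path from $x$ to $y$, and reroute $\gamma$ through it. The lowered edges are at distance at least $cn^3$ from the ends of $\gamma$, so the values of $f$ at those ends do not change. The new path lies in $\Omega$ and has $A^f\le1-2\varepsilon R\le-1$. Therefore
$$\mathbb P(\mathcal A)\ge q^Rn^{-5}\ge n^{-C}.$$
This contradicts (7.1) and Proposition 10. ∎

## 8. Proof of Theorem 2

Let $d\ge2$, and suppose $u$ is an unsaturated vertex. The functionals $\ell'\le\mu$ with $\ell'(u)=1$ form a $(d-1)$-dimensional face of the dual ball. Choose affinely independent extreme points $\ell_1,\dots,\ell_d$ of this face, and let $\ell$ be their average.

Write $z^\perp=z-\ell(z)u$. Define $A$ using $\ell$, and $A_i$ using $\ell_i$. The functionals $\ell_i-\ell$ sum to zero and span the annihilator of $u$. So there is $\eta\in(0,1/2]$ with $\max_i(\ell_i-\ell)(z)\ge2\eta|z^\perp|$. Every path with displacement $\Delta$ therefore satisfies
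$$A\ge\min_iA_i+2\eta|\Delta^\perp|.\tag{8.1}$$
Also $\psi$ vanishes only on the ray through $u$, so (2.4) applies.

### Step 1: gains between fixed balls are unlikely

*Fix $i$ and $k,\theta>0$. As $w\to\infty$, uniformly in $x,y\in\mathbb Ru$, with high probability no path in $\{|z^\perp|\le kw\}$ from $B(x,kw)$ to $B(y,kw)$ has $A_i\le-\theta w$.*

The functional $\ell_i$ is extreme in the dual ball. By Straszewicz's theorem it is a limit of exposed points, which are gradients of $\mu$. Let $U$ be its potential from Lemma 5.

By the ergodic theorem, $U(jz)/j$ converges in $L^1$ to some $g(z)$ for each $z\in\mathbb Z^d$. Shifting both endpoints by a fixed vector changes the numerator by $O(1)$ in $L^1$. So $g(z)$ is invariant under all shifts, and hence $g$ is additive. We have $\ell_i+g\le\mu$ and $\mathbb Eg=0$. Extremality forces $g=0$. Summing along coordinate directions gives $\mathbb E|U(z)|=o(|z|)$.

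Two vertices $z,z'$ are joined by $2d$ edge-disjoint paths of length at most $C|z-z'|$. By (2.2), $\|U(z)-U(z')\|_{L^{2d}}\le C|z-z'|$. Since $2d>d$, dyadic chaining gives $\|\operatorname{osc}_{B(0,w)}U\|_{L^{2d}}\le Cw$.

Cover $B(0,w)$ by $C\delta^{-d}$ balls of radius $\delta w$. The largest oscillation on these balls has $L^{2d}$ norm at most $C\delta^{1/2}w$. The values at their centres are $o(w)$ in $L^2$. Letting $\delta\to0$, we get
$$\|\operatorname{osc}_{B(0,w)}U\|_{L^2}=o(w).\tag{8.2}$$

Suppose that, along some sequence $w\to\infty$, a path as in the statement exists with probability at least $p>0$. Translate the cylinder by the multiples $j=0,1,\dots$ of a lattice vector of length $O(w)$, so that the translates are disjoint. The first $j$ at which the translated event occurs is geometric.

Let $O_j$ be the sum of the oscillations of $U$ on the balls of radius $C(j+1)w$ about $x$ and $y$. If the $j$th event occurs, Lemma 5(2) gives $U(y)-U(x)\le-\theta w+O_j$, where $x,y$ are rounded to vertices. Taking expectations,
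$$0\le-\theta w+\sum_{j\ge0}\|O_j\|_{L^2}(1-p)^{j/2}.$$
By (8.2) the sum is $o(w)$. This is a contradiction.

### Step 2: a characteristic length

A *$(w,n)$-rail* is a self-avoiding path that

* lies in $\{|z^\perp|\le w,\ -w\le\ell(z)\le n+w\}$,
* starts in $\{|\ell|\le w\}$ and ends in $\{|\ell-n|\le w\}$, and
* has $A\le w$ on every subpath.

Let $n(w)$ be the supremum of the integers $n$ for which a rail exists with probability at least $1/2$. We claim that
$$n(w)/w\to\infty,\qquad n(w)\le w^{d+3}\quad\text{for large }w.\tag{8.3}$$

For fixed $k$, consider a geodesic from $0$ to a vertex nearest $kwu$. By (2.1), with high probability it has $A=o(w)$, and all its subpaths have $A\ge\psi(\Delta)-o(w)$. Hence all its subpaths have $A=o(w)$, and it stays within $o(w)$ of $[0,kwu]$. This proves the first assertion.

For the second, suppose a rail exists with probability at least $1/2$ for some $n>w^{d+3}$. Cut it into $R$-pieces and a remainder, where $R$ is a large constant. There are $k\ge cn/R$ pieces.

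Fix a small $\theta>0$. By the van den Berg–Kesten (BK) inequality and (2.1), the probability that some rail has more than a fraction $\theta$ of fast pieces is at most
$$Cw^d\sum_{k\ge cn/R}(CR^{d})^k e^{-c\varepsilon^2R\theta k}.$$
This tends to zero if $R$ is large enough. Fast pieces have $A\ge-CR$. If at most $k/4$ pieces were slow, then for small $\theta$, (2.4) would give a subpath with $A\ge\varepsilon Rk>w$. So with probability at least $1/3$, some rail has at least $cn$ slow pieces.

For each ordered pair of vertices in the tube at $\ell^1$-distance $R$, fix a shortest path joining them. Divide the pairs into boundedly many classes, so that the paths within a class are disjoint. For some class, with probability at least $c$, a rail has at least $cn$ slow pieces whose endpoint pairs belong to it.

Lower each path of that class independently with probability $\xi=(nw^{d-1})^{-1/2}$. The density of the new law has second moment at most
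$$(1+\xi^2q^{-R})^{Cnw^{d-1}}\le C.$$
With probability at least $c$, rerouting saves at least $c\xi n\ge cw^2$. It then produces a path in $\{|z^\perp|\le2w\}$, from $B(0,Cw)$ to $B(nu,Cw)$, with $A_1\le-w$. By Cauchy–Schwarz, such a path exists with probability at least $c$ under the original law too. This contradicts Step 1 and proves (8.3).

### Step 3: gains with arbitrary endpoints are unlikely

We use two standard percolation facts. Fix $t_*$ so that $\mathbb P(t_e\le t_*)$ is close to one, and let $\mathcal C$ be the infinite cluster of edges with weight at most $t_*$.

* The probability that a given vertex lies on a path of diameter at least $s$ that avoids $\mathcal C$ is at most $Ce^{-cs}$. This is the usual Peierls estimate; see [12, Section 2].
* The probability that $x,y\in\mathcal C$ are not joined in $\mathcal C$ by at most $C|x-y|$ edges is at most $Ce^{-c|x-y|}$ [1, Theorem 1.1].

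Fix a large integer $D$ and put $w=Dv$. By (8.3), there is a sequence $v\to\infty$ along which $n(10w)/n(v)$ is bounded. Fix a large integer $L$, and set
$$n=L\,n(10w),\qquad\Omega=\{|z^\perp|\le5w,\ |\ell(z)|\le3n\}.$$

*Along this sequence, with high probability every path in $\Omega$ has $\min_iA_i\ge-\eta w$.*

Choose boundedly many lattice translates of the $(v,n(v))$-rail tube, so that each point of $\Omega$ is within $Cv$ of the axis segment of one of them. Their number may depend on $D$ and $L$, but this constant $C$ does not. Let $\mathcal R$ be the event that all of them contain rails. It is decreasing. By Harris's inequality its probability is bounded below.

The volume of $\Omega$ is polynomial in $v$. So with high probability, throughout the $Cw$-neighbourhood of $\Omega$:

* every path of diameter at least $v$ meets $\mathcal C$;
* points of $\mathcal C$ at distance between $v$ and $Cv$ are joined in $\mathcal C$ by at most $C'v$ edges.

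Assume these properties and $\mathcal R$. Suppose a path $\pi\subset\Omega$ has $A_i(\pi)<-\eta w$. Its diameter is at least $c\eta w$, which is much larger than $v$.

Choose a vertex of $\mathcal C$ on the initial part of $\pi$, up to the time it first moves distance $v$. Choose another on a nearby rail, at distance between $v$ and $Cv$ from the first. This is possible because $n(v)/v\to\infty$. Join the two vertices in $\mathcal C$. Do the same at the other end of $\pi$.

Now follow the first rail from its start, cross to $\pi$, follow $\pi$, cross to the second rail, and follow it to its end. Each rail portion and each connection has $A_i\le Cv$. Each discarded end of $\pi$ has $A_i\ge-Cv$. For large $D$, the new path therefore has $A_i\le-\eta w/2$.

It stays within $Cw$ of the line $\mathbb Ru$. Its ends are within $Cw$ of two among boundedly many deterministic points of that line. By Step 1, this has probability tending to zero.

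The existence of $\pi$ is also a decreasing event. Harris's inequality gives
$$\mathbb P(\pi\text{ exists})\,\mathbb P(\mathcal R)\le\mathbb P(\pi\text{ exists},\ \mathcal R)\to0,$$
which proves the claim.

### Step 4: path counting

Call a self-avoiding path *complete* if
$$|\Delta^\perp|\ge w,\quad\text{or}\quad|\ell(\Delta)|\ge n,\quad\text{or}\quad A\le-w.$$
Call it *bad* if it is complete and $A<\eta w$. We show that the probability $p$ that $\Omega$ contains a bad path can be made arbitrarily small.

On the event of Step 3, (8.1) shows that all paths in $\Omega$ have $A\ge-\eta w$, and that those with $|\Delta^\perp|\ge w$ have $A\ge\eta w$. A path with $\ell(\Delta)\le-n$ has $A\ge n$. It remains to treat $\ell(\Delta)\ge n$.

Place disjoint lattice translates of the $(10w,n(10w)+1)$-rail tube along the axis of $\Omega$, with $\ell$-spacing $2n(10w)+O(1)$. They contain rails independently, each with probability less than $1/2$. A path in $\Omega$ with $\ell(\Delta)\ge n$ traverses at least $L/3$ consecutive tubes.

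Except with probability $CL2^{-L/3}$, every such string of tubes includes one without a rail. The path then has a subpath with $A>10w$, so in total $A\ge10w-2\eta w$. Thus $p$ is as small as we wish if we choose first $L$ and then $v$ large.

Partition $\mathbb R^d$ into cells of length $n$ in the coordinate $\ell$, whose cross-sections are cubes of diameter $w$. Cut a self-avoiding geodesic from $0$ to a vertex nearest $Nu$ each time the current part becomes complete. There are $k\ge N/(2n)-1$ complete parts. Every part, including the remainder, has $A\ge-2w$.

A part that starts in a given cell lies in a lattice translate of $\Omega$ determined by that cell. The next part starts in one of at most $C_d$ cells. The parts are edge-disjoint, and the existence of a bad path is a decreasing event certified by the edges of that path. By the BK inequality, the probability that more than a fraction $\eta/8$ of the complete parts are bad is at most
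$$\sum_{k\ge N/(2n)-1}(2C_d)^kp^{\eta k/8}.$$
Fix $L$ and $v$ so that this tends to zero as $N\to\infty$.

With high probability the geodesic then has $A\ge k\eta w/2-2w$, which grows linearly in $N$. But (2.1) gives $A=o(N)$ in probability. This contradiction proves Theorem 2. ∎
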